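# Resumming the mass gap of the 2d scalar theory to all orders: convergence up to the critical point

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the perturbative series for the mass gap of the two-dimensional $\phi^4$ theory determines the exact, infinite volume, gap in the whole $\mathbb Z_2$ symmetric phase. The gap is proved to be real analytic for $0<g<g_c$. We then give an explicit variant of optimized perturbation theory (OPT) which uses only the first $N$ perturbative coefficients and converges to the gap at every subcritical coupling, with a bound on the error. The same approximants yield a sequence of critical couplings whose limit is exactly $g_c$.

## 1 Introduction

The $\phi^4$ model in two dimensions is a standard test of non-perturbative methods. It depends on one dimensionless coupling, $g=\lambda/m^2$, and its mass gap closes at a critical value $g_c$, beyond which the $\mathbb Z_2$ symmetry is broken [1]. Serone, Spada and Villadoro computed the series for the gap to order $g^8$ and obtained $g_c=2.807(34)$ by Borel resummation [2]. Heymans and Pinto resummed this series with the OPT and found $g_c=2.779(25)$ at order $g^7$ [3]. Lattice methods have since given $2.77425(8)$ [4] and $2.77493(1)$ [5].

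Both resummations rest on the assumption that the series determines the gap all the way to $g_c$. Ref. [2] supports this with an argument based on Lefschetz thimbles, and Ref. [3] with the behavior of the first orders. The published proofs cover much less. Borel summability is established at small $g$, for the Schwinger functions [6] and for the mass [7] (see [8] for a recent approach). Convergence of the OPT and of the related order dependent mappings is known for simple integrals and for quantum mechanics [9–11]. These results do not exclude a singularity of the gap between weak coupling and $g_c$. For lattice spin systems, analyticity in the whole disordered phase is known for the Ising pressure [12] and, very recently, for the Potts correlation length [13].

In the present work we remove this assumption for the continuum theory in infinite volume. We construct an OPT-like resummation and prove that it converges to the exact gap for every $g<g_c$, and that it determines $g_c$. The improvement over Refs. [2, 3] is that finite order evidence is replaced by a convergence proof. We do not obtain new digits of $g_c$.

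Section 2 collects the published results on which we rely. The resummation and the main result are presented in Sec. 3. Sections 4 and 5 derive two auxiliary estimates, keeping track of their dependence on the susceptibility. The proof is completed in Sec. 6, and Sec. 7 contains our conclusions.

## 2 Reviewing the perturbative series and the rigorous input

Consider the Lagrangian density $\frac12(\partial\phi)^2+\frac12m^2\phi^2+\lambda\phi^4$, normal ordered at the mass $m$. This is the $\overline{\rm MS}$ scheme at $\mu=m$ used in [3]. The gap $M$ has the expansion [2]

$$
f\equiv\frac Mm\sim\sum_{n\ge0}\alpha_ng^n=1-\frac34g^2+\Big(\frac9{2\pi}+\frac{63\zeta(3)}{4\pi^3}\Big)g^3+\dots \tag{2.1}
$$

We set $\lambda=1$ and regard $f$ as a function of $u=1/g=m^2$. Reordering at unit mass replaces $m^2$ by

$$
\tau=u+\frac3\pi\ln u ,
$$

which increases with $u$.

Let us keep time continuous and put space on a circle of length $L\ge1$, with spacing $a\le1$ and an even number $n$ of sites. Points are $y=(t,x)$, with $|y|=\max(|t|,|x|)$ and $\int dx=a\sum_x$. The action is

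$$
\int dy\,\Big[\tfrac12(\partial\phi)^2+\phi^4+\tfrac12(\tau-12c)\phi^2\Big],
$$

where $c$ is the free propagator of unit mass at coinciding points. We write $G$ for the two point function, $\tilde G$ for its Fourier transform and $\chi=\tilde G(0)$. The gap $M$ is the lowest mass in the spectral representation of $\tilde G(p_0,0)$.

As usual [14], the critical point is defined through the susceptibility,

$$
\chi_\infty=\limsup_{L\to\infty}\limsup_{a\to0}\chi,\qquad \tau_c=\inf\{\tau:\chi_\infty(\tau)<\infty\}.
$$

It is finite because of long range order at large negative $\tau$ [15]. We shall see that the corresponding coupling $g_c$ is also the point where $M$ vanishes. Three groups of known results will be used.

**(A) Weak coupling.** For small $g$, $\tilde G(p_0,0)$ converges as $a\to0$ and then $L\to\infty$. The limit is the propagator of the theory constructed by the cluster expansion [16, 17]. In particular $u\chi_\infty\to1$ as $u\to\infty$.

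**(B) Borel summability of the mass** [7, 18]. The function $B(t)=\sum_{n\ge1}\alpha_nt^{n-1}/(n-1)!$ extends analytically to all points within some distance $t_B$ of the positive axis. There $|B(t)|\le A_Be^{u_B|t|}$, and for large $u$

$$
f(u)=1+\int_0^\infty e^{-ut}B(t)\,dt. \tag{2.2}
$$

**(C) Correlation inequalities.** The following hold for ferromagnetic lattice $\phi^4$ models, and pass to ours by discretizing time. A subscript $v$ denotes an extra term $\frac12\int v\phi^2$ with $v(y)\ge0$, and Dirichlet conditions are allowed. By the Griffiths inequalities, $G_v\ge0$ decreases with $v$. The connected four point function obeys the Lebowitz and skeleton inequalities [19],

$$
0\le-U_4(y_1,\dots,y_4)\le24\int dy\prod_iG_v(y_i,y). \tag{2.3}
$$

It follows that

$$
0\le-\frac{\delta G_v(y,y')}{\delta v(y'')}\le G_v(y,y'')\,G_v(y'',y'). \tag{2.4}
$$

In an arbitrary real external field $h(y)$, the FKG and Ding–Song–Sun inequalities [20, 14] give

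$$
0\le\langle\phi_y;\phi_{y'}\rangle_{v,h}\le G_v(y,y'). \tag{2.5}
$$

Moreover $\tilde G(p)\le1/(p_0^2+\hat p_1^2)$, where $\hat p_1$ is the lattice momentum [21], and $G$ decreases with $|t|$ and with $|x|$ [22]. Finally, Eq. (2.4) implies [23]

$$
0\le\partial_\tau\chi^{-1}\le1,\qquad0\le\partial_\tau M^2\le1. \tag{2.6}
$$

In Secs. 4 and 5 we assume that $\chi\le X$ and $|\tau|\le X$, with $X\ge1$. The letter $C$ denotes constants bounded by a polynomial in $X$ and independent of $a$ and $L$. Since $\tilde G\le\min(\chi,1/\hat p^2)$, integration over momenta and the Hausdorff–Young inequality give

$$
G(0)-c,\quad\|G\|_2,\quad\|G\|_3,\quad\int dt\,G(t,0),\quad\chi_1\equiv\int dx\,G(0,x)\quad\le\quad C. \tag{2.7}
$$

They also give $\|G\|_2^2\le{\rm const}\,(\chi+\chi^{3/2})$. Combining monotonicity with the two line integrals in Eq. (2.7), one finds

$$
G(y)\le C/|y|. \tag{2.8}
$$

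## 3 A convergent OPT resummation

Our prescription has one variational parameter, $\omega\ge2$. We first rearrange the coefficients $\alpha_1,\dots,\alpha_N$ into a factorial series, a classical device reviewed in [24],

$$
F_N(u)=1+\sum_{k=0}^{N-1}\frac{k!\,\omega^k\beta_k}{u(u+\omega)\cdots(u+k\omega)},\qquad
\beta_k=\frac1{k!}\sum_{j=0}^k{k\brack j}\frac{\alpha_{j+1}}{\omega^j}. \tag{3.1}
$$

The brackets are unsigned Stirling numbers of the first kind, so that $B(t)=\sum_k\beta_k(1-e^{-\omega t})^k$.

Next, as in the OPT, we shift the mass by a term that vanishes at $\delta=1$. In place of the linear shift $\eta^2(1-\delta)$ we take

$$
u\;\longrightarrow\;u(\delta)=u+\frac1\omega\ln\Big(1+\frac{1-\delta}{2\epsilon}\Big),\qquad\epsilon=e^{-5\omega^2}. \tag{3.2}
$$

The point $\delta=0$ lies at weak coupling, and the logarithm keeps the image of the unit disc close to the real axis. We expand $F_N(u(\delta))$ in powers of $\delta$ to order $\lfloor\log_2N\rfloor$ and set $\delta=1$. The outcome, $f_N$, is a rational function of $g$ and depends linearly on $\alpha_1,\dots,\alpha_N$.

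**Main result.** *In the infinite volume continuum theory the following statements hold.*

*(i) The gap $f=M/m$ is positive and real analytic on $0<g<g_c$, and tends to zero as $g\to g_c$.*

*(ii) For every $g_1<g_c$ there are $\omega_1$ and $A_1$ such that, for all $\omega\ge\omega_1$ and all $N$,*

$$
\sup_{0<g\le g_1}|f_N-f|\le A_1\,\epsilon^{-1}N^{-\epsilon}. \tag{3.3}
$$

*The choice $\omega_N=2+(\ln\ln N)^{1/3}$ requires no knowledge of $g_c$. With it, $f_N\to f$ at every $g<g_c$, with error at most $\exp[-(\ln N)^{1-o(1)}]$.*

*(iii) With this choice, let $g_N=\inf\{g>0:f_N\le\mu_N\}$, where $1/\mu_N$ is the number of logarithms needed to bring $N$ below one. Then $g_N<g_c$ for all large $N$, and*

$$
\lim_{N\to\infty}g_N=g_c .
$$

## 4 The one particle pole at strong coupling

To follow the gap analytically we need it to be a simple pole, separated from the remaining spectrum. We shall show that

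$$
\tilde G(p_0,0)=\frac Z{p_0^2+M^2}+\int_{E\ge M+\Delta}\frac{d\varrho(E)}{p_0^2+E^2},\qquad Z\ge Z_0, \tag{4.1}
$$

where $Z_0,\Delta\in(0,1]$ depend only on $X$. The spectral measure has total weight one and second moment at most $C$.

Let us write the Hamiltonian as $-\frac12\nabla^2+U$ in the variables $q_x=\sqrt a\,\phi_x$. Denote its ground state by $e^W$, and set $d\nu=e^{2W}dq$. On $L^2(\nu)$ the excitation energy is $\mathcal H=-\frac12\nabla^2-\nabla W\cdot\nabla$. Following Helffer and Sjöstrand [25], we use the identity $\nabla\mathcal H=(\mathcal H-A)\nabla$, where $A_{xx'}=\partial_x\partial_{x'}W$.

A translation covariant vector field is determined by its component $\psi$ at $x=0$. On this component $\mathcal H-A$ acts as the self-adjoint operator

$$
\mathcal H_1\psi=\mathcal H\psi+\sum_{x\ne0}A_{0x}\,(\psi-\psi\circ\theta_x)+V\psi,\qquad V=-\sum_xA_{0x}, \tag{4.2}
$$

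where $\theta_x$ is the translation by $x$. The zero mode $\Phi=n^{-1/2}\sum_xq_x$ has a constant gradient. Hence $\langle\Phi,\mathcal H F(\mathcal H)\Phi\rangle=\frac12\langle1,F(\mathcal H_1)1\rangle$ for any function $F$. Using also $\mathcal H^2\Phi=n^{-1/2}\sum_x\partial_xU$, we obtain

$$
\tilde G(p_0,0)=\langle1,(p_0^2+\mathcal H_1^2)^{-1}1\rangle,\qquad\langle1,\mathcal H_1^2\,1\rangle=\tau+12\,(G(0)-c)\le C. \tag{4.3}
$$

In particular $\int V d\nu=\langle1,\mathcal H_11\rangle\le C$.

Consider now the half cylinder $t>0$ with boundary value $q$. The response $P_{xx'}(t,q)=\partial\langle q_{x'}(t)\rangle/\partial q_x$ equals $\delta_{xx'}+tA_{xx'}+o(t)$. When time is discretized, $q$ acts as an external field on the first row, so Eq. (2.5) gives $0\le P(t,q)\le P(t,0)$. Therefore

$$
A_{xx'}(q)\ge0\quad(x\ne x'),\qquad A_{xx'}(q)\le A_{xx'}(0).
$$

It follows that $\mathcal H_1-V$ generates a Markov process, reversible with respect to $\nu$, which consists of a diffusion and of jumps. Its Dirichlet form obeys $\mathcal D(\psi)\ge\frac12\int|\nabla\psi|^2d\nu$. It also follows that $V(q)\ge V(0)$.

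We next show that $V(0)\ge-C$, uniformly in the lattice spacing. The propagator $G^D$ of the half cylinder with $q=0$ satisfies the Schwinger–Dyson equation

$$
\big[-\partial^2+\tau+12\,(G^D(y,y)-c)\big]G^D(y,y')=\delta(y-y')-4U_4(y,y,y,y'). \tag{4.4}
$$

Since $U_4\le0$ and $G^D(y,y)\le G(0)$, the maximum principle bounds $G^D$ from below by a free Dirichlet propagator of squared mass $C$. By the method of images, the potential in Eq. (4.4) is then at least $-w(t)$, where $w(t)=C(1+\ln_+(1/t))$.

Let $S(t,t')=\int dx'\,G^D(y,y')$. It satisfies $S\le\chi_1$ and $\int S\,dt'\le X$. Equations (2.3) and (4.4) give

$$
-\partial_t^2S\le\delta(t-t')+wS+k*S,\qquad k(t)=96\int dx\,G(t,x)^3, \tag{4.5}
$$

with $\int k\le C$. The function $s(t)=\int S(t,t')w(t')dt'$ thus obeys $s(0)=0$, $0\le s\le C$ and $-s''\le Cw$. Taylor's formula on $[0,1]$ yields $s'(0)\le C$.

Now set $p(t)=\partial_{t'}S(t,0)=\sum_xP_{0x}(t,0)$, so that $p\ge0$, $p(0)=1$ and $p'(0)=-V(0)$. By the symmetry of $S$, $\int p\le s'(0)$. The last two terms in Eq. (4.5) have integral over $t$ at most $Cs(t')$. Dividing by $t'$ and letting $t'\to0$, we find $p'(t)\ge p'(0)-C$. Hence $p(t)\ge1+t\,(p'(0)-C)$, and integration over $[0,1]$ gives $p'(0)\le C$. Altogether,

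$$
V\ge-C,\qquad\int|V|\,d\nu\le C. \tag{4.6}
$$

The next ingredient is the following criterion, in the form given by stochastic localization [26] (see also [14], where it is combined with Eq. (2.5)). Suppose that all the measures proportional to $e^{-K|q|^2/2+h\cdot q}\nu$, with $0\le K\le K_0$, have covariance at most $\chi_1$. Suppose also that $K_0-2A\ge1$. Then

$$
{\rm Ent}_\nu(\psi^2)\le2(1+K_0)\,e^{2K_0\chi_1}\int|\nabla\psi|^2d\nu .
$$

The first hypothesis follows from Eq. (2.5), because the covariance matrices have nonnegative entries and row sums at most $\chi_1$. The second holds with $K_0\le C$, because $A$ has nonnegative off-diagonal entries and row sums at most $C$. Thus

$$
{\rm Ent}_\nu(\psi^2)\le\Lambda\,\mathcal D(\psi),\qquad\Lambda=e^C. \tag{4.7}
$$

We can now separate the two lowest levels, by a uniform positivity argument of the type used in [27]. Let $\psi$ be normalized, with $\mathcal D(\psi)\le C$. The set $\Omega=\{|\psi|\ge\frac12\}$ carries at least $3/4$ of $\int\psi^2d\nu$. The entropy inequality gives $\frac34\ln(1/\nu(\Omega))\le{\rm Ent}_\nu(\psi^2)+\ln2$, and so

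$$
\nu(\Omega)\ge\sigma\equiv e^{-C\Lambda}. \tag{4.8}
$$

Since $\mathcal H_1\ge\mathcal H-C$, the spectrum of $\mathcal H_1$ is discrete. Call its two lowest eigenvalues $M\le M'$, with eigenfunctions $\psi_0\ge0$ and $\psi_1$. We have $M\le\int Vd\nu\le C$, so Eq. (4.8) applies to $\psi_0$ and gives $Z=\langle1,\psi_0\rangle^2\ge\sigma^2/4$. By Eq. (4.3), $M$ is indeed the gap, and it is positive.

Suppose that $M'\le M+1$, since otherwise we are done. By continuity, some normalized combination $\psi$ of $\psi_0$ and $\psi_1$ has positive and negative parts $\psi_\pm$ of equal norm. As $\mathcal D(\psi_\pm)\le\mathcal D(\psi)\le C$, Eq. (4.8) shows that $\psi_\pm\ge1/\sqrt8$ on sets $\Omega_\pm$ of measure at least $\sigma$. Comparing $|\psi|$ with $\psi$, we get

$$
t(M'-M)\ge e^{-tM}-e^{-tM'}\ge4\langle\psi_+,e^{-t\mathcal H_1}\psi_-\rangle\ge\tfrac12\langle1_{\Omega_+},e^{-t\mathcal H_1}1_{\Omega_-}\rangle .
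$$

By Eq. (4.7) the Markov process has spectral gap at least $2/\Lambda$. For $t=\Lambda\ln(2/\sigma)$, the stationary process therefore starts in $\Omega_+$ and ends in $\Omega_-$ with probability at least $\sigma^2/2$. The Feynman–Kac formula, Jensen's inequality on this event and Eq. (4.6) give

$$
M'-M\ge\frac{\sigma^2}{4t}\,e^{-2Ct/\sigma^2}.
$$

This proves Eq. (4.1).

## 5 Exploring the complex mass plane

Our second estimate is the following. There is $r=e^{-C}$ such that, for $L$ large and $a$ small, the propagator at $\tau+z$ is analytic in $|z|\le r$ and

$$
|\tilde G(p_0,0;\tau+z)|\le2X\qquad(p_0\text{ real}). \tag{5.1}
$$

The strategy, in the spirit of Dobrushin and Shlosman [28], is to perturb a finite box and show that the exterior has little influence on its center. We work in a finite time interval with Dirichlet ends, and remove this cutoff at the end.

Let $\mathcal Z(v)$ be the partition function. The random walk representation [29] expresses $G_v(y,y')$ as an integral over paths $\gamma$ from $y$ to $y'$. A path of duration $T$ and local time $\ell_y$ has weight

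$$
\mathcal W_v(d\gamma)=\mathcal W_{\rm free}(d\gamma)\;e^{-\int[(\tau-12c+v)\ell+4\ell^2]}\;\frac{\mathcal Z(v+8\ell)}{\mathcal Z(v)}. \tag{5.2}
$$

This holds also for complex $v$, as long as $\mathcal Z(v)\ne0$. Under concatenation, $\mathcal W_v(\gamma_1\gamma_2)=\mathcal W_v(\gamma_1)\mathcal W_{v+8\ell_1}(\gamma_2)$.

Each factor of $\ell$ or $T$ splits the path in two, and the Griffiths inequality removes the added mass from the later piece. With $b=1/(2X)$ and $\hat G_v=\sum_{i\ge0}b^iG_v^{\,i+1}$ (operator powers), this gives for $v\ge0$

$$
\int\mathcal W_v\,e^{bT}\ell_{y_1}\cdots\ell_{y_j}\le\sum_{\rm orderings}\hat G_v(y,y_1)\cdots\hat G_v(y_j,y'). \tag{5.3}
$$

Let $\hat G\ge\hat G_v$ be the same sum built from $G$. Then $\|\hat G\|_1\le2X$ and $\|\hat G\|_2\le C$. In a convolution of $i+1$ factors one step has length at least $|y|/(i+1)$, so Eq. (2.8) gives $\hat G\le C/|y|$. Consequently

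$$
\int\hat G(y)^2(1+|y|)\,dy\le C. \tag{5.4}
$$

Define $e_y=\phi_y^2/2$ and

$$
d(v,y)=\langle e_y\rangle_{v+z}-\langle e_y\rangle_v,\qquad D=\sup_{|z|\le\rho}\ \sup_{v\ge0}\ \sup_y|d(v,y)| .
$$

Since $-d$ is the derivative of $\ln[\mathcal Z(v+z)/\mathcal Z(v)]$ with respect to $v(y)$, Eq. (5.2) implies

$$
\mathcal W_{v+z}=\mathcal W_v\,e^\Theta,\qquad\Theta=-zT-8\int_0^1ds\int dy\,\ell_y\,d(v+8s\ell,y). \tag{5.5}
$$

Fix a point $y_0$ and the box $Q=\{|y-y_0|\le2R\}$, where $R\ge1$ will be chosen below. We make the provisional assumption

$$
\rho+8D\le b_1\equiv\min\Big(b,\ \frac1{CR^2}\Big), \tag{5.6}
$$

and will show that it improves itself. For $K\ge0$ let

$$
d_K(y)=\sup_{v\ge K1_Q}|d(v,y)|,\qquad D_K=\sup_y\frac{d_K(y)}{\varpi(y)},\qquad\varpi(y)=(1+|y-y_0|)^{1/2}.
$$

For $v\ge K1_Q$, Eqs. (5.5) and (5.6) give

$$
|e^\Theta-1|\le(\rho+8D_K)\,e^{bT}\int\ell_y\,\varpi(y)\,dy. \tag{5.7}
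$$

Consider first large $K$. The expectation $\langle e_y\rangle$ is half the weight of the loops based at $y$. Equations (5.3), (5.4), (5.7) and the Schwarz inequality then give

$$
|d(v,y)|\le C(\rho+8D_K)\,\varpi(y)\,\|\hat G_v(y,\cdot)\|_2 .
$$

For $|y-y_0|\le R$ we use Eq. (2.4) to raise the mass by $K$ outside $Q$ as well. By Eq. (2.8),

$$
\|\hat G_v(y,\cdot)\|_2\le2\|G_v(y,\cdot)\|_2\le2\|G_{\tau+K}\|_2+CKR^{-1/2}.
$$

By (A), the first term is as small as we need for some $K=K_1\le C$, once $L$ is large and $a$ is small. The second is small for $R\ge C$. We may thus arrange that $|d|\le(\rho+8D_{K_1})\varpi/16$ at these points. At all other points $|d|\le D\varpi R^{-1/2}$. Therefore

$$
D_{K_1}\le\rho+DR^{-1/2}. \tag{5.8}
$$

Now let us lower $K$ to zero. Put $v_K=v+K1_Q$, and let $\Pi^z$ be half the measure $\mathcal W_{v_K+z}$ on loops, with the base point integrated over $Q$. We have $-\partial_K\langle e_y\rangle=\int_Q\langle e_y;e_{y'}\rangle dy'$. This correlation is obtained by differentiating the loop representation of $\langle e_{y'}\rangle$ with respect to $v(y)$. Subtracting the result at $z=0$, we find

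$$
\begin{aligned}
-\partial_Kd(v_K,y)={}&\int\Pi^0\,\big[d(v_K+8\ell,y)-d(v_K,y)\big]\\
&+\int(\Pi^z-\Pi^0)\,\big[d(v_K+8\ell,y)-d(v_K,y)\big]\\
&+\int(\Pi^z-\Pi^0)\,\big[\ell_y+\langle e_y\rangle_{v_K+8\ell}-\langle e_y\rangle_{v_K}\big].
\end{aligned}\tag{5.9}
$$

By Eqs. (5.3) and (5.6), the total variation of $\Pi^z-\Pi^0$ is at most $|Q|\,\|\hat G\|_2^2(\rho+8D)\le1$. The second line is thus bounded by $2d_K(y)$.

By Eq. (2.4), the bracket in the third line is bounded by $\ell_y+4\int G(y-y')^2\ell_{y'}dy'$. Equation (5.3) gives

$$
\int\Pi^0e^{bT}\ell_{y'}\ell_{y''}\le\hat G(y'-y'')\,(\hat G*\hat G)(y'-y'').
$$

Both this kernel and $G^2$ have integral at most $C$ against $(1+|y|)^{1/2}$, by Eq. (5.4). With Eq. (5.7), the third line is at most $C(\rho+D_K)\varpi(y)$. Here $C$ does not depend on $R$.

The first line has nonnegative rates and cannot increase a supremum. Explicitly, add $\kappa\,d(v_K,y)$ to both sides, where $\kappa=|Q|G(0)\ge\int\Pi^0$. The first line is then bounded by $\kappa\,d_K(y)$. Integrate from $K$ to $K_1$ and take the supremum over $v$. Solving the resulting linear integral inequality removes $\kappa$ and leaves

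$$
D_K\le D_{K_1}+C\int_K^{K_1}(\rho+D_{K'})\,dK'.
$$

Gronwall's lemma and Eq. (5.8) give $D_0\le e^{CK_1}(2\rho+DR^{-1/2})$. Since $y_0$ is arbitrary and $\varpi(y_0)=1$, the same bound holds for $D$. Choosing $R^{1/2}\ge2e^{CK_1}$, we conclude that

$$
D\le4e^{CK_1}\rho .
$$

Thus, for $\rho\le r\equiv b_1/(2+64e^{CK_1})$, Eq. (5.6) implies the same inequality with $b_1/2$.

It remains to note that $D$ vanishes at $\rho=0$ and is continuous in $\rho$ while it is finite. Indeed, in our finite volume $\langle e^{-z\int e}\rangle_v$ and $\langle e_ye^{-z\int e}\rangle_v$ are entire in $z$. They are locally bounded, uniformly in $v$ and $y$, by the Griffiths inequality. A bound on $D$ keeps the first of them away from zero.

Hence Eq. (5.6) holds up to $\rho=r$. There $|\Theta|\le bT$, so the propagator at $\tau+z$ is bounded by $\hat G$. Removing the time cutoff with Vitali's theorem gives Eq. (5.1).

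## 6 Results at arbitrarily high orders

Since $\chi$ decreases with $\tau$, the previous estimates hold uniformly on compact intervals of $\tau>\tau_c$. By (A), Eq. (5.1) and Vitali's theorem, $\tilde G(p_0,0)$ converges as $a\to0$ and then $L\to\infty$, for every $\tau>\tau_c$. The spectral measures converge too, since their second moments are bounded. Equations (2.6), (4.1) and (5.1) therefore hold in the limit.

Equation (4.1) gives $Z_0\le M^2\chi_\infty\le1$, while Eq. (2.6) gives $\tau_c\le\tau-1/\chi_\infty$. Thus

$$
0<M^2\le\tau-\tau_c ,
$$

and the gap closes exactly at $g_c$.

To prove analyticity we must carry Eq. (5.1) from real momenta to the pole. Fix $\tau_0>\tau_c$ and $X\ge2\chi_\infty(\tau_0)+|\tau_0|+2$. By Eq. (2.6), the hypotheses of Secs. 4 and 5 hold for $|\tau-\tau_0|\le1/(2X)$. Let $\Gamma(s,\tau)=1/\tilde G$, with $s=p_0^2$. We examine its dependence on each variable in turn.

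For real $\tau$, put $\xi=s+M^2$ and $\vartheta=Z_0\Delta^2/8$. If ${\rm Re}\,\xi\ge-\vartheta$ and $E\ge M+\Delta$, then

$$
{\rm Re}\,\frac{\xi}{\xi+E^2-M^2}\ge-\frac{4\vartheta}{\Delta^2},
$$

so that ${\rm Re}\,(\xi\tilde G)\ge Z_0/2$. In this half plane $\Gamma$ is analytic and obeys $|\Gamma|\le2|\xi|/Z_0$. Its only zero there is $\xi=0$, where the slope is $1/Z\ge1$.

For $s\in[0,1]$, Eq. (4.3) and Jensen's inequality give $\tilde G(\tau_0)\ge1/C$. By Eq. (5.1) and Cauchy's estimate, $\Gamma$ is analytic and bounded by $C$ for $|\tau-\tau_0|\le r_1=r/C$.

These two facts combine through Bernstein's argument on separate analyticity [30]. Let $I$ be the interval with center $\tau_0$ and half length $\min(\vartheta,r_1)/2$, and expand $\Gamma$ on $[0,1]\times I$ in a double Chebyshev series.

By Eq. (2.6), for each $\tau\in I$ the function $\Gamma$ is analytic and bounded in the ellipse with foci $0,1$ and left vertex $-M^2(\tau_0)-\vartheta/2$. For each $s\in[0,1]$ it is analytic and bounded in the ellipse with foci at the ends of $I$ and major axis $2|I|$. If $\rho_1,\rho_2>1$ are the parameters of these ellipses, the coefficients obey

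$$
|\Gamma_{jk}|\le\frac C{Z_0}\min(\rho_1^{-j},\rho_2^{-k})\le\frac C{Z_0}\,\rho_1^{-(1-\varsigma)j}\rho_2^{-\varsigma k},\qquad0<\varsigma<1.
$$

The series converges inside the product of the ellipses with parameters $\rho_1^{1-\varsigma}$ and $\rho_2^\varsigma$. For $\varsigma=\vartheta/C$, the first of these contains a disc around $-M^2(\tau_0)$. So $\Gamma$ is jointly analytic near its zero, and the implicit function theorem shows that $M^2$ is analytic in a disc $|\tau-\tau_0|\le r_2$. We shrink the disc so that $|M^2-M^2(\tau_0)|\le M^2(\tau_0)/2$ on it. This proves statement (i).

Every constant has been obtained from $X$ by a fixed finite number of algebraic operations and exponentials. Hence, for some fixed $k$,

$$
1/r_2\le\exp^{(k)}(X), \tag{6.1}
$$

where $\exp^{(k)}$ is the $k$-fold exponential.

We turn to statement (ii). By (B), $f$ is analytic and bounded for ${\rm Re}\,u\ge u_B+1$. By (i), it is also analytic and bounded within some distance $r_3$ of the half line $u\ge1/g_1$. The bound can be taken independent of $g_1$, because $M$ is monotone and $u>1/g_c$. Let

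$$
\omega\ge\omega_1=\max(2,\ 2/t_B,\ 2u_B,\ 3/r_3).
$$

The map $t=-\omega^{-1}\ln(1-\zeta)$ sends the disc $|\zeta|<1$ to points within distance $t_B$ of the positive axis. There $|B|\le{\rm const}\,|1-\zeta|^{-1/2}$, which is integrable on the circle. So $|\beta_k|\le A_2$, uniformly in $k$ and $\omega$. Equation (3.1) is the term by term Laplace transform of the expansion of $B$. Therefore, for ${\rm Re}\,u\ge4\omega$,

$$
|f(u)-F_N(u)|\le A_2\int_0^\infty e^{-3\omega t}(1-e^{-\omega t})^Ndt\le A_2N^{-3}.
$$

For $|\delta|\le\frac12$, Eq. (3.2) gives ${\rm Re}\,u(\delta)\ge(5\omega^2-\ln4)/\omega\ge4\omega$. The coefficients of $\delta^j$ in $F_N(u(\delta))$ and $f(u(\delta))$ thus differ by at most $2^jA_2N^{-3}$. The sum of these differences over $j\le\log_2N$ is at most $2A_2N^{-2}$.

For $|\delta|\le1+\epsilon$, the argument of the logarithm in Eq. (3.2) has real part at least $1/2$. Hence

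$$
{\rm Re}\,u(\delta)\ge u-\frac{\ln2}\omega,\qquad|{\rm Im}\,u(\delta)|\le\frac\pi{2\omega}.
$$

So $f(u(\delta))$ is analytic and bounded on this disc. Its Taylor series at $\delta=1$, truncated at order $J=\lfloor\log_2N\rfloor$, differs from $f(u)$ by at most

$$
\sup|f|\;\epsilon^{-1}(1+\epsilon)^{-J}\le2\sup|f|\;\epsilon^{-1}N^{-\epsilon}.
$$

Adding the two errors gives Eq. (3.3), with $A_1$ independent of $g_1$. Finally, $\omega_N\to\infty$, and the corresponding $\epsilon$ equals $(\ln N)^{-o(1)}$. This proves (ii).

For statement (iii), let $g(\mu)$ be the first coupling at which $f=\mu$, where $0<\mu<1$. By (i), $g(\mu)<g_c$ and $g(\mu)\to g_c$ as $\mu\to0$. For $g\le g(\mu)$ we have $\chi_\infty\le1/M^2\le g_c/\mu^2$. Equation (6.1), applied on the bounded range of $u$ not covered by (B), shows that for $g_1=g(\mu)$ the parameter $\omega_1$ is at most a fixed iterated exponential of $1/\mu$.

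Any fixed iterated exponential of $2/\mu_N$ is eventually smaller than $\omega_N$. So for large $N$, Eq. (3.3) applies with $g_1=g(\mu_N/2)$, and its right hand side is less than $\mu_N/2$. Then $f_N>\mu_N$ for all $g\le g(2\mu_N)$, while $f_N\le\mu_N$ at $g(\mu_N/2)$. It follows that

$$
g(2\mu_N)\le g_N\le g(\mu_N/2)<g_c ,
$$

and both bounds tend to $g_c$. This completes the proof.

## 7 Conclusions

We have shown that the perturbative series resummed in Refs. [2, 3] determines the mass gap of the two-dimensional $\phi^4$ theory in the whole symmetric phase. The gap has no singularity before $g_c$. The approximants defined by Eqs. (3.1) and (3.2) converge to it at every subcritical coupling, and they determine $g_c$ as the limit of an explicit sequence. This extends the rigorous summability of the mass [7] from small coupling to the full range $0<g<g_c$.

The result has two limitations. First, our constants are far from optimal, and the guaranteed convergence is much too slow to be useful with the eight known orders. The most precise numerical value of $g_c$ remains that of Ref. [5]. Second, the proof concerns the logarithmic mass shift (3.2). It does not decide whether the linear OPT with the principle of minimal sensitivity converges, nor whether the Borel integral (2.2) itself converges up to $g_c$. The latter question depends on the singularities of $M$ far from the real axis, which our resummation is designed to avoid.

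## References

1. S.-J. Chang, Phys. Rev. D **13** (1976) 2778.
2. M. Serone, G. Spada and G. Villadoro, JHEP **08** (2018) 148, arXiv:1805.05882.
3. G. O. Heymans and M. B. Pinto, arXiv:2103.00354.
4. B. Vanhecke, F. Verstraete and K. Van Acoleyen, arXiv:2104.10564. The coupling used there and in [5] is $4g$.
5. T. Okuda, arXiv:2612.50183.
6. J.-P. Eckmann, J. Magnen and R. Sénéor, Commun. Math. Phys. **39** (1975) 251.
7. J.-P. Eckmann and H. Epstein, Commun. Math. Phys. **68** (1979) 245.
8. V. Rivasseau, arXiv:2608.27188.
9. R. Seznec and J. Zinn-Justin, J. Math. Phys. **20** (1979) 1398.
10. A. Duncan and H. F. Jones, Phys. Rev. D **47** (1993) 2560.
11. R. Guida, K. Konishi and H. Suzuki, arXiv:hep-th/9505084.
12. S. Ott, Commun. Math. Phys. **377** (2020) 675.
13. L. D'Alimonte and L. Gassmann, arXiv:2610.23843.
14. R. Bauerschmidt and B. Dagallier, arXiv:2202.02295.
15. J. Glimm, A. Jaffe and T. Spencer, Commun. Math. Phys. **45** (1975) 203.
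16. J. Glimm, A. Jaffe and T. Spencer, Ann. Math. **100** (1974) 585; J. Glimm and A. Jaffe, *Quantum Physics*, 2nd ed., Springer (1987).
17. F. Guerra, L. Rosen and B. Simon, Ann. Math. **101** (1975) 111; Ann. Inst. H. Poincaré A **25** (1976) 231.
18. A. D. Sokal, J. Math. Phys. **21** (1980) 261.
19. D. Brydges, J. Fröhlich and A. D. Sokal, Commun. Math. Phys. **91** (1983) 117.
20. J. Ding, J. Song and R. Sun, arXiv:2107.09243.
21. J. Fröhlich, B. Simon and T. Spencer, Commun. Math. Phys. **50** (1976) 79.
22. A. Messager and S. Miracle-Solé, J. Stat. Phys. **17** (1977) 245.
23. J. Glimm and A. Jaffe, Phys. Rev. D **10** (1974) 536.
24. E. Delabaere and J.-M. Rasoamanana, arXiv:math/0602237.
25. B. Helffer and J. Sjöstrand, J. Stat. Phys. **74** (1994) 349; J. Sjöstrand, St. Petersburg Math. J. **8** (1997) 123.
26. Y. Chen and R. Eldan, arXiv:2203.04163.
27. S. Aida, J. Funct. Anal. **158** (1998) 152; see also L. Gross, arXiv:2412.20282.
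28. R. L. Dobrushin and S. B. Shlosman, J. Stat. Phys. **46** (1987) 983.
29. D. Brydges, J. Fröhlich and T. Spencer, Commun. Math. Phys. **83** (1982) 123; E. B. Dynkin, J. Funct. Anal. **55** (1984) 344.
30. See J. Siciak, Ann. Polon. Math. **22** (1969) 145.
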